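\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathcal C}
\newcommand{\K}{\mathcal K}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathbf g}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\ssm}{\smallsetminus}

\title[WP length and drilled mapping tori]{Weil--Petersson translation length and the complexity of drilled mapping tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the mapping torus of a pseudo-Anosov map of normalized Weil--Petersson translation length $L$ contains a link of transverse and level curves whose complement is hyperbolic and can be triangulated with at most $KL$ tetrahedra, for a universal constant $K$. Linear growth is optimal in every genus. This gives a sharp quantitative form of the finiteness theorem of Leininger, Minsky, Souto and Taylor. The proof builds a metric of bounded curvature and volume $O(L)$ on the mapping torus in which short loops can be made transverse or level.
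\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a connected, oriented surface of finite type with $\chi(S)<0$, let $\phi$ be an orientation-preserving pseudo-Anosov homeomorphism of $S$, and let $M_\phi$ be its mapping torus. We study how the Weil--Petersson (WP) translation length $\|\phi\|_{wp}$ constrains the topology of $M_\phi$, uniformly in $S$. Set
\[
L(\phi)=\sqrt{|\chi(S)|}\,\|\phi\|_{wp},\qquad \Phi_{wp}(L)=\{\phi : L(\phi)\le L\},
\]
where $\phi$ ranges over pseudo-Anosov maps of all surfaces, closed or punctured.

Following Leininger, Minsky, Souto and Taylor \cite{LMST}, call a link in $M_\phi$ \emph{monotonic} if, after an isotopy of the foliation by fibers, each component is \emph{transverse} to the leaves or is \emph{level}, meaning that it lies in one leaf. Their main theorem \cite[Theorem 1.4]{LMST} says that one can drill a monotonic link from each $M_\phi$, $\phi\in\Phi_{wp}(L)$, so that only finitely many manifolds result. The proof repeatedly discards unspecified finite sets of Dehn filling slopes, and it gives no bound on the number or the complexity of these manifolds.

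Our main theorem gives the optimal bound on their complexity. For a finite-volume hyperbolic $3$--manifold $N$, let $\Delta(N)$ be the least number of tetrahedra in a topological triangulation of $N$, taken to be ideal if $N$ has cusps.

\begin{theorem}\label{main}
There is a universal constant $K$ with the following property. For every pseudo-Anosov $\phi\colon S\to S$ there is a monotonic link $\C_\phi\subset M_\phi$, possibly empty, such that
\begin{enumerate}
\item $M_\phi\ssm\C_\phi$ is hyperbolic and
\[
\Delta(M_\phi\ssm\C_\phi)\le K\sqrt{|\chi(S)|}\,\|\phi\|_{wp};
\]
\item the transverse components of $\C_\phi$ meet each leaf in at most $K|\chi(S)|$ points.
\end{enumerate}
\end{theorem}

\begin{remark}[Sharpness]
By Penner \cite{Penner} and Linch \cite{Linch}, there are $L_0>0$ and maps $\phi_g\in\Phi_{wp}(L_0)$ on the closed surfaces of every genus $g\ge2$. Then $\phi_g^n\in\Phi_{wp}(nL_0)$, and the mapping torus of $\phi_g^n$ has volume at least $nv_0$, where $v_0$ is the least volume of a hyperbolic $3$--manifold. Drilling increases volume, and $\vol(N)\le v_3\Delta(N)$, where $v_3$ is the volume of the regular ideal tetrahedron. So any hyperbolic link complement in this mapping torus has $\Delta\ge nv_0/v_3$. Thus the linear rate in (1) cannot be lowered in any genus.
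\end{remark}

There are at most $(24n)^{2n}$ ways to pair the faces of $n$ tetrahedra. Hence the theorem of \cite{LMST} follows, with a bound.

\begin{corollary}\label{list}
There is a universal $K'$ such that, for $L\ge2$, the set $\{M_\phi\ssm\C_\phi:\phi\in\Phi_{wp}(L)\}$ contains at most $L^{K'L}$ homeomorphism types.
\end{corollary}

Theorem~\ref{main} also gives new information about the dilatation $\lambda(\phi)$, through Linch's inequality $\|\phi\|_{wp}\le\sqrt{2\pi|\chi(S)|}\log\lambda(\phi)$.

\begin{corollary}\label{teich}
For every pseudo-Anosov $\phi$ we have $\Delta(M_\phi\ssm\C_\phi)\le\sqrt{2\pi}\,K\,|\chi(S)|\log\lambda(\phi)$.
\end{corollary}

Farb, Leininger and Margalit \cite{FLM} proved that a bound on $|\chi(S)|\log\lambda(\phi)$ leaves only finitely many mapping tori once the singular orbits are removed. Agol \cite{Agol}, Agol--Tsang \cite{AT} and Tsang \cite{Tsang} made this effective by counting the tetrahedra of veering triangulations. Their bounds are exponential in $|\chi(S)|\log\lambda(\phi)$. Corollary~\ref{teich} is linear, at the price of drilling a different link which may have level components.

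For large $L$, the set $\Phi_{wp}(L)$ contains infinitely many conjugacy classes in every genus, produced by Dehn twisting \cite[Corollary 1.2]{LMST}. Apart from twisting, their number is polynomial, with degree linear in $L$. Call a set of mapping classes
\[
\{T_{\alpha_1}^{k_1}\cdots T_{\alpha_n}^{k_n}\psi : k_1,\dots,k_n\in\Z\}
\]
a \emph{twist family of rank $n$}. Here $\psi$ is fixed, and $T_{\alpha_i}$ is the Dehn twist in a fixed curve $\alpha_i$.

\begin{corollary}\label{count}
There is a universal $K''$ such that, for every $S$ and $L\ge2$, the elements of $\Phi_{wp}(L)$ defined on $S$ lie, up to conjugacy, in at most $(L|\chi(S)|)^{K''L}$ twist families, each of rank at most $K''L$.
\end{corollary}

This is a WP counterpart of Leininger and Margalit's polynomial count of maps with small dilatation \cite{LM}.

Two other results are close to Theorem~\ref{main}. Brock--Bromberg \cite{BB} and Kojima--McShane \cite{KM}, refining work of Brock \cite{Brock}, bound the hyperbolic volume of $M_\phi$ linearly in $L(\phi)$. By J\o rgensen--Thurston and Kobayashi--Rieck \cite{KR}, the thick part of $M_\phi$ therefore has a triangulation with $O(L(\phi))$ tetrahedra. This does not give Theorem~\ref{main}, because the cores of the Margulis tubes are not known to be monotonic. Our proof uses neither the volume inequality nor the arguments of \cite{LMST}. We have not computed $K$. Also, \cite{LMST} obtains finiteness from a bound on hyperbolic volume alone, and we claim no estimate under that weaker hypothesis.

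\subsection{Outline}
We replace the hyperbolic metric on $M_\phi$ by one that is adapted to the fibration. The WP axis of $\phi$ provides hyperbolic metrics $g_t$ on the fibers. Such horizontal lifts also appear in recent work of Rudd \cite{Rudd} on scalar curvature, volume and WP length. We need a two-sided bound on sectional curvature. The difficulty is that $\|\phi\|_{wp}$ controls $\partial_tg_t$ only in $L^2$.

We therefore let the spacing between the fibers vary from point to point. A stopping time $T(p)$, in the style of Calder\'on and Zygmund, measures how long the metric near $p$ stays almost constant. Averaging the local products $g_t+T(p)^{-2}ds^2$ gives a metric of bounded curvature, and the maximal ergodic theorem shows that its volume is $O(L(\phi))$. Since this metric is locally close to a product, a short loop can be straightened to a transverse or level one.

Cheeger--Gromov theory encloses the thin part in regions bounded by tori, and the rest of $M_\phi$ has a triangulation of linear size. The straightened loops force the cores of the resulting solid tori to be monotonic. Matveev's complexity then lets us cut along the tori without controlling their geometry.

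Section~\ref{S:background} collects the results we quote, and Section~\ref{S:top} contains the topological arguments. Section~\ref{S:drill} proves Theorem~\ref{main} and Corollary~\ref{count}, assuming the metric, which is constructed in Section~\ref{S:construct}.

\section{Background}\label{S:background}

From now on we fix $\phi$ and write $M=M_\phi$, $G=\pi_1M$ and $\ell=\|\phi\|_{wp}$. Let $u\colon G\to\Z$ be the homomorphism given by the fibration. The letter $C$ denotes a universal constant that may change from line to line. Two quantities are \emph{comparable} if their ratio lies between $1/C$ and $C$.

\subsection{The horizontal lift of the axis}\label{S:lift}
By Daskalopoulos--Wentworth \cite{DW} (see also \cite{Wolpert03}), $\ell>0$ and $\phi$ translates a WP geodesic by distance $\ell$. Parametrize this geodesic with speed $\ell$. Representing its tangent vectors by harmonic Beltrami differentials lifts it to a path of hyperbolic metrics \cite{Tromba,Wolpert86}. The lift is canonical, and hence equivariant. We obtain an identification $\widetilde M=\widetilde S\times\R$ and a smooth family of complete hyperbolic metrics $g_t$ on $\widetilde S$ with the following properties.
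\begin{itemize}
\item The group $G$ commutes with the vertical flow $(x,t)\mapsto(x,t+s)$. An element $\gamma$ maps the leaf at height $t$ isometrically to the leaf at height $t+u(\gamma)$.
\item The tensor $h_t=\partial_tg_t$ is the real part of a holomorphic quadratic differential. Its norm $|h_t|$ is bounded on $\widetilde S$, locally uniformly in $t$.
\item We have $\int_S|h_t|^2\,dA=c_0\ell^2$ for a universal constant $c_0$.
\end{itemize}
Since $h_t$ is traceless, the area form $dA$ does not depend on $t$. So $dm=dA\,dt$ is a flow-invariant measure on $M$, with $m(M)=2\pi|\chi(S)|$. We write $d_t$ and $B_t(x,r)$ for distance and balls in $(\widetilde S,g_t)$.

\subsection{Manifolds of bounded curvature}
Call a complete Riemannian metric on $M$ \emph{$\kappa$--bounded} if its sectional curvatures lie in $[-\kappa,\kappa]$ and $\widetilde M$ has injectivity radius at least $1/\kappa$. For $p\in M$ with lift $\tilde p$, put
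\[
\rho(p)=\tfrac12\min_{\gamma\in G\ssm\{1\}}d(\tilde p,\gamma\tilde p).
\]
The function $\rho$ is $1$--Lipschitz, and it equals the injectivity radius of $M$ wherever either is less than $1/\kappa$. If the volume is finite, then each set $\{\rho\ge\epsilon\}$, $\epsilon>0$, is compact.

\begin{proposition}\label{thickthin}
For each $\kappa\ge1$ there is $\epsilon_0\in(0,1/\kappa)$ as follows. For each $\epsilon\in(0,\epsilon_0]$ there are $\epsilon'\in(0,\epsilon)$ and $D>0$, depending only on $\kappa$ and $\epsilon$, such that the following hold for every $\kappa$--bounded metric of finite volume on $M$.
\begin{enumerate}
\item The elements of $G$ that move a given point of $\widetilde M$ less than $2\epsilon$ generate a virtually nilpotent group.
\item There is a closed subset $Y\subset M$, which is a codimension-zero submanifold bounded by finitely many tori, with $\{\rho\le\epsilon'\}\subset\inter Y$ and $Y\subset\{\rho<\epsilon\}$.
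\item There is a smooth triangulation of $M$ in which the simplices meeting $\{\rho\ge\epsilon\}$ have diameter at most $\epsilon$ and number at most $D\vol(M)$.
\end{enumerate}
\end{proposition}

These facts are standard, and we recall where they come from. Part (1) is the Margulis lemma \cite{BK}.

Part (2) is the three-dimensional case of the Cheeger--Gromov decomposition. By \cite[Theorem 0.1]{CG2}, an open set containing $\{\rho\le\epsilon_0\}$ carries an $F$--structure of positive rank, in which the orbit through $p$ has diameter at most $c_1\rho(p)$ for a universal $c_1$. Put $a=1+c_1$ and $\epsilon'=\epsilon/(4a^2)$. Take a smooth function with values in $[0,1]$ that equals $0$ on $\{\rho\le a\epsilon'\}$ and $1$ on $\{\rho\ge2a\epsilon'\}$. Average it over the local torus actions, as in \cite[\S1]{CG1}. The result is invariant, and equals $0$ on $\{\rho\le\epsilon'\}$ and $1$ on $\{\rho\ge\epsilon/2\}$. Let $Y$ be its sublevel set at a regular value in $(0,1)$. Each component of $\partial Y$ is a closed orientable surface with an $F$--structure of positive rank, so it has Euler characteristic zero \cite[\S1]{CG1}. See also \cite[\S3]{CT} for the choice of saturated boundaries.

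For (3), a complete manifold with bounded curvature and injectivity radius bounded below has a triangulation whose simplices are uniformly bilipschitz to a regular Euclidean simplex of any prescribed small size \cite{Bowditch,BDG}. Apply this after multiplying the metric by $r^{-2}$, where $r$ is a smoothing of $\min(\rho,\epsilon)$ with $|\nabla r|$ and $r|\nabla^2r|$ bounded. The rescaled metric satisfies these hypotheses. The simplices meeting $\{\rho\ge\epsilon\}$ then have small diameter and definite volume in the original metric.

\subsection{Matveev complexity}\label{S:matveev}
Let $c(Z)$ denote the complexity of a compact $3$--manifold $Z$, that is, the least number of vertices of a simple spine. We use three of its properties, due to Matveev \cite{Matveev}; see also \cite[\S1]{Martelli}.
\begin{itemize}
\item If $Z$ has a triangulation with $n$ tetrahedra, then $c(Z)\le Cn$.
\item If $Z'$ is a component of $Z$ cut along an incompressible surface, then $c(Z')\le c(Z)$.
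\item If $\inter Z$ is hyperbolic of finite volume, then $c(Z)=\Delta(\inter Z)$.
\end{itemize}

\section{Topological preliminaries}\label{S:top}

By Thurston's theorem $M$ is hyperbolic. So $M$ is irreducible, and every embedded torus $\Sigma\subset M$ bounds a region $R_\Sigma$ which is a solid torus, a cusp neighborhood, or a compact subset of a ball. In each case $\pi_1R_\Sigma$ and $\pi_1\Sigma$ have the same image in $G$.

For a link $\K$, let $|u|(\K)$ be the sum of $|u(k)|$ over its components $k$. If $\K$ is monotonic, this is the number of points in which its transverse components meet a leaf.

In this section we fix a monotonic link $\K\subset M$ with no null-homotopic component. A \emph{tube} is a region with boundary disjoint from $\K$ which is either a cusp neighborhood or a solid torus containing at least one component of $\K$.

\subsection{Tubes}

\begin{lemma}\label{tubes}
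The manifold $M\ssm\K$ is irreducible, and the boundary of every tube is incompressible in it. Two tubes with disjoint boundaries are disjoint or nested.
\end{lemma}

\begin{proof}
A ball in $M$ contains no component of $\K$, which gives irreducibility. The boundary of a cusp neighborhood is incompressible already in $M$. Let $V$ be a compact tube. Every meridian disk of $V$ meets $\K$, since $V$ contains a homotopically nontrivial component of $\K$. If $\partial V$ had a compressing disk outside $V$, then the union of $V$ with a neighborhood of that disk would be bounded by a sphere. The ball bounded by this sphere cannot contain $V$. So it would be the rest of $M$, and $G$ would be cyclic, which is false.

If tubes $V,V'$ with disjoint boundaries are neither disjoint nor nested, then $M\ssm\inter V\subset V'$. But $\pi_1(M\ssm\inter V)$ surjects onto $G$, while $\pi_1V'$ is abelian. This is a contradiction.
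\end{proof}

The next lemma uses the familiar straightening of incompressible surfaces in products, due to Waldhausen.

\begin{lemma}\label{cores}
Every incompressible torus in $M\ssm\K$ bounds a tube. Moreover, any finite family of disjoint compact tubes has cores that form a monotonic link $\C$ with $|u|(\C)\le|u|(\K)$.
\end{lemma}

\begin{proof}
Let $\K_t$ be the union of the transverse components, and let $S^\circ$ be a fiber punctured along $\K_t$. Choose leaves $S_1,\dots,S_n$, with $n\ge2$, which together contain all level components. They cut $M\ssm\K_t$ into blocks $S^\circ\times[0,1]$. Since the level components are homotopically nontrivial, the surface $F=\bigcup S_i\ssm\K$ is $\pi_1$--injective in $M\ssm\K$.

Let $\Sigma$ be a finite union of disjoint incompressible tori in $M\ssm\K$. Isotope it in $M\ssm\K$ to meet $F$ in as few curves as possible. By irreducibility, these curves are homotopically nontrivial in both $\Sigma$ and $F$. No torus lies in a block, because $\pi_1S^\circ$ contains no $\Z^2$. So $F$ cuts $\Sigma$ into incompressible annuli.

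By \cite[\S3]{Waldhausen}, each annulus either \emph{spans} its block, joining the two ends, or is parallel to an annulus $A$ in one end. In the second case $A$ contains a level component of $\K$, since otherwise pushing across $A$ would remove intersection curves. That component is parallel to $\partial A$. Hence each torus of $\Sigma$ is of one of two types.
\begin{itemize}
\item[(a)] It contains a curve that is nontrivial in $G$ and on which $u$ vanishes.
\item[(b)] All its annuli span. It then contains a loop crossing the $S_i$ always in the same direction, and $u\ne0$ on this loop.
\end{itemize}
In neither case does the torus lie in a ball of $M$. So it bounds a cusp neighborhood or a solid torus, and such a solid torus meets $\K$ by incompressibility. This proves the first claim.

For the second, let $\Sigma$ be the union of the boundaries of the given tubes, isotoped as above. Consider first the tubes $V$ on which $u$ is nonzero. Then $u$ is injective on $\pi_1V$, so $\partial V$ is not of type (a), and all its annuli span. By \cite[\S3]{Waldhausen} we can change the product structures on the blocks so that all these annuli are vertical. This gives a foliation of $M$ by fibers, isotopic to the original one, which still has the $S_i$ as leaves and is transverse to each such $\partial V$. The solid torus $V$ now fibers over the circle, necessarily with disks as fibers. So $V$ has a transverse core. Each component of $\K$ in $V$ is homotopic to a nonzero power of this core, which gives $|u|(\C)\le|u|(\K)$.

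Now suppose that $u$ vanishes on $V$. Then $V$ contains a level component $\alpha\subset S_i$, and it suffices to show that $\alpha$ is a core of $V$. Any root of $\alpha$ in $G$ lies in $\ker u=\pi_1S$, where simple curves are primitive. So $\alpha$ generates $\pi_1V$, and $V$ lifts to the cover of $M$ with group $\langle\alpha\rangle$. This cover is the product of an open annulus with $\R$, and $\alpha$ lifts to the core of one of the annuli. The complement of the lifted curve is therefore $T^2\times\R$. The torus $\partial V$ separates the two ends of this complement, so it is isotopic to $T^2\times\{0\}$. Thus $V\ssm\alpha\cong T^2\times[0,\infty)$, and $\alpha$ is a core.
\end{proof}

\subsection{Passing to a hyperbolic complement}
We now take an outermost JSJ piece, much as in Martelli's proof of the filling property of complexity \cite{Martelli}.

\begin{proposition}\label{outer}
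Let $W$ be the complement in $M$ of the interiors of finitely many disjoint tubes. Suppose that $W\subset\inter Z$ for a compact submanifold $Z\subset M\ssm\K$. Then there is a monotonic link $\C\subset M$ with hyperbolic complement such that
\[
\Delta(M\ssm\C)\le c(Z)\qquad\text{and}\qquad|u|(\C)\le|u|(\K).
\]
\end{proposition}

\begin{proof}
The manifold $W$ is compact, and it is irreducible because no ball of $M$ contains a tube. By Lemma~\ref{tubes}, $\partial W$ is incompressible in $M\ssm\K$. Hence so are the JSJ tori of $W$, and each of them bounds a tube by Lemma~\ref{cores}.

Among these tubes and the given ones, take those that are maximal under inclusion. They are disjoint by Lemma~\ref{tubes}, and the complement $W'$ of their interiors is a JSJ piece of $W$. The hyperbolic manifold $M$ is obtained from $W'$ by Dehn filling, so $W'$ is not Seifert fibered. By Thurston's hyperbolization theorem, $\inter W'$ is hyperbolic.

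Let $\C$ be the monotonic link of cores of the compact maximal tubes, given by Lemma~\ref{cores}. Then $M\ssm\C\cong\inter W'$. The surface $\partial W'$ is incompressible in $M\ssm\K$, and therefore in $Z$. By Section~\ref{S:matveev}, $\Delta(M\ssm\C)=c(W')\le c(Z)$.
\end{proof}

\section{Drilling the mapping torus}\label{S:drill}

The geometric input is the following proposition, which we prove in Section~\ref{S:construct}. The fibers and the measure $m$ are those of Section~\ref{S:lift}.

\begin{proposition}\label{model}
There is a universal $\kappa\ge1$ such that $M$ carries a $\kappa$--bounded metric $\g$ with the following properties.
\begin{enumerate}
\item $\vol(M,\g)\le\kappa L(\phi)$.
\item If $\rho(p)\le1/\kappa$, then the ball $B(p,\kappa\rho(p))$ contains a knot $k$ that is not null-homotopic in $M$ and is either transverse to the fibers or contained in one. Moreover,
\[
|u(k)|\le\kappa\,\rho(p)^{-2}\,m\big(B(p,\rho(p))\big).
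\]
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorem~\ref{main}}
Give $M$ the metric $\g$. Apply Proposition~\ref{thickthin} with $\epsilon=\epsilon_0(\kappa)$ to obtain $\epsilon'$ and $Y$, and put $\eta=\epsilon'/(\kappa+4)$. The constants $\epsilon,\epsilon',\eta$ are universal. Let $Y_1,\dots,Y_n$ be the components of $Y$ that meet $\{\rho\le\eta\}$.

\medskip\noindent
\emph{Step 1: each $\pi_1Y_j$ has abelian image in $G$.}
Since $G$ is a torsion-free Kleinian group, each nontrivial virtually nilpotent subgroup lies in a unique maximal abelian subgroup, and maximal abelian subgroups are their own normalizers. For $\tilde p\in\widetilde M$ lying over $\{\rho<\epsilon\}$, let $H(\tilde p)$ be the maximal abelian subgroup containing all elements that move $\tilde p$ less than $2\epsilon$. A nontrivial such element also moves nearby points less than $2\epsilon$, so $H(\tilde p)$ is locally constant. It is therefore equal to a single group $H$ on a component of the preimage of $Y_j$. The stabilizer of that component normalizes $H$, and so lies in $H$.

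\medskip\noindent
\emph{Step 2: a monotonic knot in each $Y_j$.}
By Step 1, $Y_j\ne M$. So $\partial Y_j$ is nonempty, and $\rho>\epsilon'$ on it. Hence there is a point $p_j\in Y_j$ with $\rho(p_j)=\eta$. We have $\rho\le\epsilon'$ on $B(p_j,(\kappa+3)\eta)$, so this ball lies in $\inter Y_j$.

Let $k_j\subset B(p_j,\kappa\eta)$ be the knot given by Proposition~\ref{model}. Then $\K=\bigcup k_j$ is a monotonic link with no null-homotopic component, and
\begin{equation}\label{far}
d(\K,\partial Y)\ge3\eta.
\end{equation}
The balls $B(p_j,\eta)$ are disjoint, so
\begin{equation}\label{strands}
|u|(\K)\le\kappa\eta^{-2}m(M)\le C|\chi(S)|.
\end{equation}

\medskip\noindent
\emph{Step 3: each $Y_j$ lies in a tube.}
Suppose that none of the regions $R_\Sigma$, for $\Sigma$ a component of $\partial Y_j$, contains $Y_j$. Then $M$ is obtained from $Y_j$ by attaching these regions. Since $\pi_1R_\Sigma$ and $\pi_1\Sigma$ have the same image in $G$, van Kampen's theorem shows that $\pi_1Y_j$ surjects onto $G$. This contradicts Step 1.

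So some $V_j=R_\Sigma$ contains $Y_j$. As $V_j$ contains $k_j$, it does not lie in a ball, and hence it is a tube for $\K$. By Lemma~\ref{tubes}, the maximal tubes among the $V_j$ are disjoint. Let $W$ be the complement of their interiors. Then
\[
W\subset\{\rho>\eta\},\qquad\partial W\subset\partial Y\subset\{\rho>\epsilon'\}.
\]
In particular $W$ is compact. The link $\K$ lies in the tubes, so $d(\K,W)\ge3\eta$ by \eqref{far}.

\medskip\noindent
\emph{Step 4: counting tetrahedra.}
Take the triangulation of Proposition~\ref{thickthin}(3), with $\eta$ in place of $\epsilon$. Let $P$ be the union of the closed simplices that meet $W$. A point of $P$ either lies in $W$ or is within $\eta$ of $\partial W$, so $\rho>\eta$ on $P$. Thus the simplices meeting $P$ have diameter at most $\eta$, and they number at most $C\vol(M,\g)\le CL(\phi)$.

Let $Z$ be the regular neighborhood of $P$ in the second barycentric subdivision. It contains $W$ in its interior. It lies within $2\eta$ of $W$, so it misses $\K$. It is triangulated with at most $CL(\phi)$ tetrahedra, so $c(Z)\le CL(\phi)$. Proposition~\ref{outer} and \eqref{strands} now give the required link $\C_\phi$. \qed

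\subsection{Counting twist families}

\begin{proof}[Proof of Corollary~\ref{count}]
To each $\phi\in\Phi_{wp}(L)$ on $S$ we attach four pieces of data:
\begin{itemize}
\item the oriented manifold $N=M_\phi\ssm\C_\phi$;
\item the partition of its cusps into transverse, level and original ones;
\item the class $u\in H^1(N;\Z)$;
\item on each level cusp, the \emph{framing slope}, cut out by the leaf containing that component.
\end{itemize}

Suppose that $\phi$ and $\phi'$ have the same data. The meridian of a transverse component is the unique slope on its cusp on which $u$ vanishes. The meridian of a level component meets the framing slope once. So $M_{\phi'}$ is obtained from $M_\phi$ by $1/k_i$ surgeries, relative to the framing slopes, on the level components $\alpha_1,\dots,\alpha_n$, which we order by height. The surgered manifold fibers with class $u$ and monodromy $T_{\alpha_1}^{\pm k_1}\cdots T_{\alpha_n}^{\pm k_n}\phi$. A fibration is determined up to isotopy by its class, so $\phi'$ is conjugate into a twist family depending only on $\phi$ and $\C_\phi$.

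It remains to count the data. There are at most $L^{CL}$ choices of $N$. The number of cusps and $b_1(N)$ are at most $CL$. In particular $n\le CL$, and there are at most $3^{CL}$ partitions.

Put $R=\lceil K+1\rceil\,|\chi(S)|$. By Theorem~\ref{main}(2), $u$ has Thurston norm at most $R$ in $N$. Nonzero integral classes have norm at least $1$, so distinct integral classes of norm at most $R$ are distinct modulo $2R+1$. This leaves at most $(2R+1)^{CL}$ choices of $u$.

Finally, let $\alpha$ be a level component. Remove $\C_\phi$ from the leaf containing $\alpha$, and let $F$ be a component of the result adjacent to $\alpha$. It is $\pi_1$--injective in $N$, as in Lemma~\ref{cores}, and $|\chi(F)|\le R$. If $F$ were an annulus, both its ends would lie in the cusp of $\alpha$ because $N$ is hyperbolic, and $S$ would be a torus. So $F$ is an essential surface of negative Euler characteristic. By \cite[Theorem 5.1]{Agol00}, its boundary slope has length at most $6R$ on the maximal horotorus of that cusp. All slopes there have length at least $1$, so at most $CR^2$ slopes are this short. The product of all these bounds is at most $(L|\chi(S)|)^{CL}$.
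\end{proof}

\section{Constructions and estimates}\label{S:construct}

We now prove Proposition~\ref{model}, working in $\widetilde M=\widetilde S\times\R$. All constructions are $G$--invariant.

\subsection{The distortion function}
Define $w\colon\widetilde M\to(0,\infty)$ by
\[
w(x,t)^2=\frac{\ell^2}{|\chi(S)|}+\int_{\widetilde S}e^{-2d_t(x,y)}\,|h_t(y)|^2\,dA(y).
\]
We have $\int_{\mathbb H^2}e^{-2d(x,y)}\,dA(y)=2\pi/3$, and $h_t$ is bounded locally uniformly in $t$. So $w$ is finite, and it is continuous by dominated convergence. It satisfies
\begin{align}
w(y,t)&\le e^{d_t(x,y)}\,w(x,t),\label{harnack}\\
|\nabla^jh_t|(x)&\le C\,w(x,t)\qquad(j=0,1,2),\label{cauchy}\\
\int_Mw^2\,dm&\le C\ell^2.\label{energy}
\end{align}
The first inequality is the triangle inequality. The second, where norms and derivatives are taken in $g_t$, is the Cauchy estimate for a holomorphic quadratic differential in terms of its $L^2$ norm on a unit ball of $\mathbb H^2$. For the third, the kernel is symmetric and $\pi_1S$--invariant, so unfolding gives
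\[
\int_Sw(x,t)^2\,dA(x)=2\pi\ell^2+\frac{2\pi}3\int_S|h_t|^2\,dA.
\]
Because we work in $\widetilde S$, none of these estimates involves the injectivity radius of the fibers.

\subsection{The stopping time}
For $p=(x,t)$ and $\tau>0$, set
\[
F_p(\tau)=\tau^{1/2}\int_{t-\tau}^{t+\tau}w(x,s)^{3/2}\,ds.
\]
This increases strictly from $0$ to $\infty$, and
\begin{equation}\label{scaling}
F_p(a\tau)\le a^{1/2}F_p(\tau)\qquad(0<a\le1).
\end{equation}
Let $\delta>0$ be a small universal constant, fixed in Lemma~\ref{frozen}, and define $T(p)$ by
\[
F_p(T(p))=\delta^{3/2}.
\]
Then $T$ is positive, continuous and $G$--invariant. H\"older's inequality gives
\begin{equation}\label{holder}
\int_{t-T(p)}^{t+T(p)}w(x,s)\,ds\le2\delta.
\end{equation}
Any exponent strictly between $1$ and $2$ could replace $3/2$. It must exceed $1$ for \eqref{scaling}, and it must be less than $2$ for the maximal inequality in Lemma~\ref{maximal}.

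\begin{lemma}\label{frozen}
For a suitable $\delta$ the following holds. Let $p=(x,t)$ and $|s-t|\le T(p)$. Then on $B_t(x,2)$ we have $\frac12g_t\le g_s\le2g_t$, and the first two covariant derivatives of $g_s$ with respect to $g_t$ are bounded by $C$.
\end{lemma}

\begin{proof}
Let $s$ move away from $t$. As long as $g_s\le4g_t$ on $B_t(x,2)$, this ball lies in $B_s(x,4)$. By \eqref{harnack} and \eqref{cauchy}, we then have
\[
|\nabla_s^jh_s|_{g_s}\le C\,w(x,s)\qquad(j=0,1,2)
\]
on the ball, where $\nabla_s$ is the Levi-Civita connection of $g_s$. Integrating the case $j=0$ and using \eqref{holder} gives $e^{-C\delta}g_t\le g_s\le e^{C\delta}g_t$. Fix $\delta$ so that $e^{C\delta}\le2$. By continuity, these estimates then hold for all $|s-t|\le T(p)$.

Let $\Gamma_s=\nabla_s-\nabla_t$, and write $*$ for contractions. We have $\partial_s\Gamma_s=g_s^{-1}*\nabla_sh_s$, so $|\Gamma_s|\le C$ by \eqref{holder}. Next,
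\[
\partial_s\nabla_t\Gamma_s=\nabla_s(\partial_s\Gamma_s)+\Gamma_s*\partial_s\Gamma_s
\]
is bounded by $Cw(x,s)$, so $|\nabla_t\Gamma_s|\le C$. Since $\nabla_tg_s=\Gamma_s*g_s$, the lemma follows.
\end{proof}

For $p=(x,t)$ and $0<r\le1$, define the box
\[
Q(p,r)=B_t(x,r)\times\big(t-rT(p),\,t+rT(p)\big).
\]

\begin{lemma}\label{slow}
Let $A=2e^6$. If $q\in Q(p,\frac12)$, then $A^{-1}T(p)\le T(q)\le AT(p)$.
\end{lemma}

\begin{proof}
Write $p=(x,t)$ and $q=(y,s)$, and put $p'=(x,s)$. Comparing intervals of integration gives
\[
F_{p'}\big(\tfrac12T(p)\big)\le F_p(T(p))\le F_{p'}\big(\tfrac32T(p)\big).
\]
Hence $\frac12T(p)\le T(p')\le\frac32T(p)$.

By Lemma~\ref{frozen} at $p$, we have $d_s(x,y)\le1$. By the same lemma at $p'$, we have $d_{s'}(x,y)\le2$ whenever $|s'-s|\le T(p')$. So \eqref{harnack} gives $F_q(T(p'))\le e^3\delta^{3/2}$, and \eqref{scaling} gives $F_q(e^{-6}T(p'))\le\delta^{3/2}$. Thus $T(q)\ge e^{-6}T(p')$. This argument used only $d_s(x,y)\le1$, so we may exchange $p'$ and $q$ to get $T(p')\ge e^{-6}T(q)$.
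\end{proof}

\begin{lemma}\label{maximal}
We have $\int_MT^{-2}\,dm\le C\ell^2$, and consequently $\int_MT^{-1}\,dm\le CL(\phi)$.
\end{lemma}

\begin{proof}
Let $f=w^{3/2}$ and
\[
f^*(x,t)=\sup_{\tau>0}\frac1{2\tau}\int_{t-\tau}^{t+\tau}f(x,s)\,ds.
\]
The vertical flow preserves $m$. So Wiener's dominated ergodic theorem \cite{Wiener} gives $\|f^*\|_{4/3}\le C\|f\|_{4/3}$ on $(M,m)$, with an absolute constant. By the definition of $T$, we have $\delta^{3/2}\le2T^{3/2}f^*$. Therefore, using \eqref{energy},
\[
\int_MT^{-2}\,dm\le C\int_M(f^*)^{4/3}\,dm\le C\int_Mw^2\,dm\le C\ell^2.
\]
The second claim follows from the Cauchy--Schwarz inequality and $m(M)=2\pi|\chi(S)|$.
\end{proof}

\subsection{Averaging product metrics}
For $p=(x,t)$, let $\g_p$ be the metric on $\widetilde M$ given in coordinates $(y,s)$ by
\[
\g_p=g_t+T(p)^{-2}\,ds^2.
\]
Here $t$ is held fixed, so $\g_p$ is isometric to $\mathbb H^2\times\R$. In this metric the boxes $Q(p,r)$ have a shape independent of $p$.

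Put $r=1/(10A^2)$. Fix a smooth even function $\beta\colon\R\to[0,1]$ that equals $1$ on $[-r/2,r/2]$ and has support in $(-r,r)$. Set
\[
b_p(y,s)=\beta\big(d_t(x,y)\big)\,\beta\Big(\frac{s-t}{T(p)}\Big),
\]
a smooth function supported in $Q(p,r)$, and define
\[
\g(q)=\int_{\widetilde M}b_p(q)\,\g_p(q)\,\frac{dm(p)}{T(p)}.
\]
We integrate over all centers $p$, rather than summing over a net, so that $\g$ is $G$--invariant however collapsed $M$ may be.

\begin{lemma}\label{compare}
The tensor $\g$ is a smooth Riemannian metric. For every $p_0$, it is comparable to $\g_{p_0}$ on $Q(p_0,r)$, and its first two covariant derivatives with respect to $\g_{p_0}$ are bounded there by $C$.
\end{lemma}

\begin{proof}
Write $p_0=(x_0,t_0)$ and $T_0=T(p_0)$. Let $q=(y,s)\in Q(p_0,r)$, and suppose that $q\in Q(p,r)$ for some $p=(x,t)$. Applying Lemma~\ref{slow} twice gives
\[
A^{-2}T_0\le T(p)\le A^2T_0,\qquad\text{so}\qquad|t-t_0|\le r(A^2+1)T_0\le T_0/5.
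\]
Thus Lemma~\ref{frozen} compares $g_t$ with $g_{t_0}$ on $B_{t_0}(x_0,2)$. It shows that $d_{t_0}(x_0,x)\le3r$, and so $p\in Q(p_0,\frac12)$. It also shows that, at $q$, the metric $\g_p$ is comparable to $\g_{p_0}$, and that $\g_p$ and $b_p$ have first and second $\g_{p_0}$--derivatives bounded by $C$.

By Lemma~\ref{slow}, the box $Q(p_0,\frac12)$ has measure at most $C$ for $dm/T$. It is relatively compact, so we may differentiate under the integral sign. This gives smoothness, the bound $\g\le C\g_{p_0}$, and the bounds on derivatives.

For the lower bound, Lemmas~\ref{frozen} and~\ref{slow} show that $b_p(q)=1$ for every $p\in Q(q,r/(4A))$. This box has measure at least $1/C$ for $dm/T$. Hence $\g(q)\ge C^{-1}\g_{p_0}(q)$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Proposition~\ref{model}]
By Lemma~\ref{compare}, the sectional curvatures of $\g$ are universally bounded. Also, each point of $\widetilde M$ has a neighborhood of definite size on which $\g$ is comparable to the metric of $\mathbb H^2\times\R$. So $\g$ is complete, and unit balls in $\widetilde M$ have definite volume. By \cite{CGT}, the injectivity radius of $\widetilde M$ has a universal lower bound. The volume form of $\g$ is comparable to $dm/T$, so (1) follows from Lemma~\ref{maximal}.

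For (2), write $\rho=\rho(p)$, and suppose that $\rho$ is below a small universal constant. Let $\tilde p=(x,t)$ be a lift of $p$, and let $\gamma\ne1$ move it by $2\rho$. By Lemma~\ref{compare},
\[
\gamma\tilde p\in Q(\tilde p,C\rho)\subset Q(\tilde p,r).
\]
In particular $|u(\gamma)|\le C\rho\,T(p)$.

Suppose first that $u(\gamma)\ne0$. The $\g_{\tilde p}$--geodesic from $\tilde p$ to $\gamma\tilde p$ has $\g$--length at most $C\rho$, and the height changes along it at a constant nonzero rate. It therefore projects to a loop that is transverse to the fibers and crosses them all in the same direction. Rounding the corner and perturbing slightly gives a transverse knot $k\subset B(p,C\rho)$ representing $\gamma$.

Suppose instead that $u(\gamma)=0$. Then the fiber through $p$ contains a homotopically nontrivial loop at $p$ of $g_t$--length at most $C\rho$. A shortest such loop is simple, and it lifts to an arc in $Q(\tilde p,C\rho)$. Rounding its corner gives a level knot $k\subset B(p,C\rho)$. It is nontrivial in $G$ because the fiber is $\pi_1$--injective.

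In both cases $|u(k)|\le C\rho\,T(p)$. The ball $B(\tilde p,\rho)$ embeds in $M$ and contains $Q(\tilde p,\rho/C)$, so
\[
m\big(B(p,\rho)\big)\ge C^{-1}\rho^3\,T(p).
\]
Hence $|u(k)|\le C\rho^{-2}m(B(p,\rho))$. Taking $\kappa$ sufficiently large completes the proof.
\end{proof}

\end{document}
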